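# Generic uniqueness in the inverse problem of anisotropic elastodynamics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a Baire-generic smooth elastic medium in three dimensions, with all 21 stiffness components and the density unknown, is determined among all smooth media by its dynamic Dirichlet-to-Neumann map. Finite-time measurements on any open part of the boundary suffice. No symmetry, convexity or non-trapping assumption is made. The result also holds for piecewise smooth media with unknown interfaces.

## 1. Introduction

Let $\Omega\subset\mathbb R^3$ be a bounded connected open set with smooth boundary. Let $\mathcal V$ be the 22-dimensional space of pairs $m=(C,\rho)$, where $\rho\in\mathbb R$ and $C$ is a symmetric bilinear form on symmetric $3\times3$ matrices. Let $\mathcal V_+$ be the cone where $C$ is positive definite and $\rho>0$. A medium $m:\Omega\to\mathcal V_+$ defines
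$$P_mu=\rho\,\partial_t^2u-\operatorname{div}(C\varepsilon(u)),\qquad \varepsilon(u)=\tfrac12(\nabla u+\nabla u^t).$$
Let $\Gamma\subset\partial\Omega$ be open and nonempty, and let $T>0$. Solve $P_mu=0$ with zero initial data and with Dirichlet data supported in $(0,T)\times\Gamma$. The Dirichlet-to-Neumann (DN) map $\Lambda_m^{\Gamma,T}$ sends these data to the traction on $(0,T)\times\Gamma$. The inverse problem is to determine $m$, including its interfaces, from this map. It is the motivation for Hansen's analysis of anisotropic transmission problems [H].

### Previous results

For isotropic media, uniqueness holds under geometric conditions [Ra, Z], and interfaces are recovered under a convex foliation condition [SUV, BHKU]. For sufficiently smooth isotropic media and full boundary data, the geometric conditions were recently removed [DDDZ].

For anisotropic media, interior uniqueness has required special structure.

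- Piecewise analytic transversely isotropic or orthorhombic media, and piecewise constant media with curved interfaces, are treated in [HNZ, CNO].
- Some parameters of smooth transversely isotropic media are recovered under convexity assumptions in [HUV].

For general anisotropy, a generic constant tensor is determined by a piece of its slowness surface [HILV]. For general smooth media, the best result I know is that of Ilmavirta, Salo, Schlüter and Windisch [ISSW]: generic pairs of media with equal DN maps agree *on the boundary*. They leave the normal derivatives open. They present their theorem as a first step towards the conjecture that the DN map determines generic $C$ and $\rho$ throughout $\Omega$.

### New results

We prove that conjecture in dimension three, with genericity in the sense of Baire.

An *interface* is a compact embedded surface $N\subset\Omega$ without boundary, possibly empty or disconnected. If $\Omega_i$ are the components of $\Omega\setminus N$, put $\mathcal M^l(N)=\prod_i C^l(\overline\Omega_i;\mathcal V_+)$. Let $c(m)>0$ be the smallest phase speed of $m$. Let $d_\Gamma(x)$ be the distance from $x$ to $\Gamma$ along paths in $\overline\Omega$.

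**Theorem A.** *There is an absolute integer $k_0$ with the following property. For each smooth interface $N$ and each $k_0\le l\le\infty$, there is a dense $G_\delta$ set $\mathcal G\subset\mathcal M^l(N)$ for which the following holds. Let $m\in\mathcal G$, and let $m'\in\mathcal M^{k_0}(N')$ be any medium with any $C^{k_0}$ interface $N'$. If $\Lambda_m^{\Gamma,T}=\Lambda_{m'}^{\Gamma,T}$ for some $\Gamma$ and $T$, then*
$$m=m'\quad\text{almost everywhere on }\{x\in\Omega:2d_\Gamma(x)<c(m)T\}.$$
*In particular, $m=m'$ on $\Omega$ if $T>2\sup d_\Gamma/c(m)$.*

Only one of the two media is assumed generic, and no gauge freedom remains. We also determine all boundary derivatives.

**Theorem B.** *There is a closed semialgebraic set $\mathcal E\subset\mathcal V_+$ of codimension at least two with the following property. Suppose $m,m'$ are $C^j$ near $p\in\Gamma$, where $j\ge1$, that $m(p)\notin\mathcal E$, and that $\Lambda_m^{\Gamma,T}=\Lambda_{m'}^{\Gamma,T}$. Then $m-m'$ and its derivatives up to order $j$ vanish on $\partial\Omega$ near $p$.*

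Theorem A gives neither a stability estimate nor a test for whether a given $C^\infty$ medium belongs to $\mathcal G$. Uniqueness for every smooth medium remains open.

### Method

Suppose non-uniqueness holds on a non-meagre set of smooth media. By compactness it then holds for a medium which is $C^K$, for some large $K$, but nowhere much smoother. Such a medium scatters waves at every point.

At the edge of the region where the two media are known to agree, we use this scattering three times. It forces the second medium to be almost $C^K$. It then reveals which rays intersect, and this determines $C/\rho$. Finally, its next-order term determines $\rho$.

We use the Stroh formalism as presented in [H, Appendix B]. The use of intersecting rays is inspired by broken geodesic rigidity [KLU] and by microlocal Born inversion [SH]. Lemma 6 adapts the Kohn variational principle of scattering theory.

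**Conventions.** Dot products are bilinear. We write $a\odot b=\frac12(a\otimes b+b\otimes a)$ and $a^2=a\odot a$. For $V=(C_V,\rho_V)\in\mathcal V$, put
$$V[u,u']=C_V\big(\varepsilon(u),\overline{\varepsilon(u')}\big)-\rho_V\,\partial_tu\cdot\overline{\partial_tu'}.$$
We fix an absolute integer $k\ge24$, large enough for the fixed number of differentiations in Section 3, and take $k_0=k+1$.

## 2. Algebra of the slowness surface

In this section $m\in\mathcal V_+$ is constant. Put
$$A(\xi)_{ik}=C_{ijkl}\xi_j\xi_l,\qquad f(\xi,\tau)=\det(A(\xi)-\rho\tau^2I).$$
The form $q\cdot A(\xi)q=C(q\odot\xi,q\odot\xi)$ is symmetric in $q$ and $\xi$. Hence $A(\xi)=\mathcal A(\xi^2)$ for a symmetric operator $\mathcal A$ on symmetric matrices. We also write $\mathcal A(E,E')=\operatorname{tr}(\mathcal A(E)E')$. The map $C\mapsto\mathcal A$ is a linear bijection, with inverse $C_{ijkl}=\mathcal A_{ikjl}+\mathcal A_{iljk}-\mathcal A_{ijkl}$.

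Given a real unit vector $n$, we write $\xi=\eta+sn$ with $\eta\perp n$. Consider three conditions.

- **(G1)** The gradient of $f$ has finitely many zeros in $\mathbb{CP}^3$.
- **(G2)** There are no real $\nu\ne0$ and two-dimensional subspace $\Pi\subset\mathbb R^3$ such that $\partial_\nu f(\xi,\tau)=0$ for all $\xi\in\Pi$ and all $\tau$.
- **(G3)** For no $n$ can one write $f=g^2-\Delta(\eta,\tau)$ with $g$ a complex cubic form.

Let $\mathcal E$ be the closure of the set where one of them fails. Call $m$ *good* if $m\notin\mathcal E$.

**Lemma 1.** *$\mathcal E$ is semialgebraic of codimension at least two.*

*Proof.* The conditions are semialgebraic, and taking the closure preserves dimension. We may take $\rho=1$ and count dimensions in the 21-dimensional space of operators $\mathcal A$.

*(G1).* We allow complex $\mathcal A$. Symmetric matrices with an eigenspace of dimension at least two form the irreducible four-dimensional cone $\mathcal D=\{\mu I+a^2\}$. For $\xi\neq0$, the evaluation $\mathcal A\mapsto\mathcal A(\xi^2)$ is onto. Thus
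$$\mathcal I=\{(\mathcal A,[\xi]):\mathcal A(\xi^2)\in\mathcal D\}$$
is irreducible of dimension 21. It projects onto $\mathbb C^{21}$: either $\mathcal A(\xi^2)=0$ for some $\xi\ne0$, or the points $[\mathcal A(\xi^2)]$ form a surface in $\mathbb{CP}^5$, which meets the threefold $\mathbb P\mathcal D$. The positive-dimensional components of the fibres therefore fill a set of dimension at most 20. Its image has dimension at most 19.

At any other singular point, $A(\xi)-\tau^2$ has a one-dimensional kernel $\mathbb Cq$, and its adjugate is a nonzero multiple of $q^2$. With $\mu=\tau^2$, singularity gives
$$\mathcal A(\xi^2)q=\mu q,\qquad \mathcal A(q^2)\xi=0,\qquad \mu\,q\cdot q=0.$$
For independent $q,\xi$, these impose five independent affine conditions on $\mathcal A$, with four parameters $([q],[\xi],\mu)$. For $q\parallel\xi$ we have $\mu=0$, with three conditions and two parameters. This incidence set has dimension at most 20. Its infinite fibres again lie over a set of dimension at most 19.

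*(G2).* Fix $\nu$ and $\Pi$, which depend on four parameters. If (G2) fails for them, then $\partial_\nu\operatorname{tr}A=\partial_\nu\operatorname{tr}A^2=0$ on $\Pi$. That is,
$$\mathcal A(I,\xi\odot\nu)=0,\qquad \operatorname{tr}\big(\mathcal A(\xi^2)\mathcal A(\xi\odot\nu)\big)=0\qquad(\xi\in\Pi).$$
Since $\operatorname{tr}A(\nu)>0$, we have $\nu\notin\Pi$. The first identity imposes two conditions on $\mathcal A(I)$. Fix $\mathcal A(I)$. The remaining variable is a symmetric operator $X$ on the five-dimensional space $I^\perp$, and the second identity gives four quadratic equations for it.

The symmetric matrices are the direct sum of $\mathbb RI$, $\operatorname{Sym}^2\Pi$ and $\Pi\odot\nu$. So each nontrivial combination of the four equations has quadratic part $\sum_{i=1}^r\operatorname{tr}(X(E_i)X(E_i'))$, where $r\in\{1,2\}$ and the $2r$ matrices are independent modulo $I$. Their images under $X$ range over a subspace of codimension $\binom{2r}2$ in $(I^\perp)^{2r}$. The quadratic part thus has rank at least $10r-2\binom{2r}2=8$.

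The critical set of each combination has codimension at least eight. The union of these sets over $\mathbb{RP}^3$ has codimension at least five. Elsewhere the four equations have independent differentials. The total codimension is at least $2+4-4=2$.

*(G3).* Fix $n$ and suppose $f=g^2-\Delta$. The polynomial $g(\xi,\tau)^2-g(\xi,-\tau)^2$ is independent of $s$, whereas $g(\xi,\tau)+g(\xi,-\tau)$ has degree three in $s$. Hence $g$ is even in $\tau$, say $g=g_3-\tau^2g_1$.

Write $f=a_6-\tau^2a_4+\tau^4a_2-\tau^6$. Then $a_6-g_3^2$, $a_4-2g_1g_3$ and $a_2-g_1^2$ are independent of $s$. Consequently
$$(\partial_na_2)^2a_6-a_2(n)a_4^2$$
has degree at most four in $s$.

Let $\gamma_j>0$ be the eigenvalues of $A(n)$, and let $e_1,e_2,e_3$ be their elementary symmetric functions. The coefficient of $s^8$ gives $4e_1e_3=e_2^2$, which is one condition on $A(n)$. The coefficient of $s^6$ is $e_1\mathcal A(\Xi,\eta^2)$ plus terms determined by $\mathcal A|_{n\odot\mathbb R^3}$, where
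$$\Xi=4e_1\operatorname{adj}A(n)-2e_2(e_1I-A(n)).$$
By $4e_1e_3=e_2^2$, the squared eigenvalues of $\Xi$ are $4e_2^2e_3/\gamma_j$. So $\Xi$ has rank three and does not lie in $n\odot\mathbb R^3$. With $\mathcal A|_{n\odot\mathbb R^3}$ fixed, this coefficient therefore imposes three independent affine conditions. Varying $n$ leaves codimension at least $1+3-2=2$. ∎

For the rest of this section $m$ is good. By (G1), $f$ is irreducible. By Serre's criterion, $\mathbb C[\xi,\tau]/(f)$ is integrally closed, because the singular set of this hypersurface has codimension at least two in it.

Fix $n$. Near a point $(\eta,\tau)$ where the six roots $s_j$ of $f$ are distinct, they are holomorphic and homogeneous of degree one. They generate a splitting field over $\mathbb K=\mathbb C(\eta,\tau)$. A suitable fixed column of the adjugate gives null vectors $q_j\not\equiv0$ of $A(\eta+s_jn)-\rho\tau^2$. These are permuted by the Galois group.

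**Lemma 2.** *The Galois group is primitive: an invariant equivalence relation on the roots has one class or six. Moreover, $\det(q_i,q_j,n)\not\equiv0$ for $i\ne j$.*

*Proof.* The group is transitive, so the classes have equal size.

Suppose they have size two. The partner $s'$ of a root $s$ lies in $\mathbb K(s)$ and is integral over $\mathbb C[\eta,\tau]$. Integral closedness and homogeneity give $s'=as+\ell(\eta,\tau)$ with $\ell$ linear. Also $s=as'+\ell$, so $a=-1$. Then $\ell=\frac13\sum s_j$ is real and independent of $\tau$. The symmetry $s\mapsto\ell-s$ makes $\partial_nf$ vanish on $s=\ell/2$, contrary to (G2).

Suppose they have size three. Then $f=(g+\sqrt\Delta\,g')(g-\sqrt\Delta\,g')$, where $\Delta\in\mathbb C[\eta,\tau]$ is squarefree and $g,g'\in\mathbb K[s]$. By integrality of the roots, $g$ and $\Delta g'^2$ are homogeneous polynomials. Since $\Delta$ is squarefree, so is $g'$ a homogeneous polynomial. If $g'$ is constant, (G3) fails. Otherwise $f$ is singular along the curve $g=g'=0$, and (G1) fails.

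Finally, the $q_j$ span three-space, since they are the first components of an eigenbasis of the matrix $S$ below. By transitivity, none is identically parallel to $n$. Thus $\det(q_i,q_j,n)\equiv0$ defines an invariant equivalence relation. It cannot have a single class. ∎

Put $A_0=A(n)$, $(A_1)_{ik}=C_{ijkl}n_j\eta_l$ and $A_2=A(\eta)$. The Stroh matrix
$$S=S_m=\begin{pmatrix}-A_0^{-1}A_1&A_0^{-1}\\ \rho\tau^2-A_2+A_1^tA_0^{-1}A_1&-A_1^tA_0^{-1}\end{pmatrix}$$
has eigenvalues $s_j$ and eigenvectors $z_j=(q_j,(s_jA_0+A_1)q_j)$. It is symmetric for the form $\langle(q,l),(q',l')\rangle=q\cdot l'+l\cdot q'$, because
$$\langle Sz,z'\rangle=(l-A_1q)\cdot A_0^{-1}(l'-A_1q')+q\cdot(\rho\tau^2-A_2)q'.$$

For two zeros $(\xi,\tau),(\xi',\tau)$ of $f$ with null vectors $q,q'$, define the *Born amplitude*
$$V\{\xi,\xi'\}=C_V(q\odot\xi,q'\odot\xi')-\rho_V\tau^2q\cdot q'.$$
Differentiating the preceding formula in $m$ gives
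$$\langle(\partial_VS)z_i,z_j\rangle=-V\{\eta+s_in,\eta+s_jn\}.\tag{1}$$
The symmetries of $C$ give $A_1n=A_0\eta$ and $A_2n=A_1^t\eta$. Hence
$$S(n,0)=(-\eta,\rho\tau^2n).\tag{2}$$

**Lemma 3.** *Let $M=S_{m'}-S_m$ with $m'\in\mathcal V_+$, or let $M=\partial_VS$. Fix $\tau\ne0$. Suppose that for all $\eta$ in a nonempty open subset of the real plane $n^\perp$, the matrices $S$ and $M$ have a common proper nonzero invariant subspace. Then $m'=m$, respectively $V=0$.*

*Proof.* After shrinking the open set, the roots are distinct and the subspace is spanned by a fixed subset of the $z_j$. Join $i$ to $j$ if $\langle Mz_i,z_j\rangle\not\equiv0$. This graph is Galois invariant. By orthogonality of the $z_j$, analyticity and homogeneity, it is disconnected. Lemma 2 shows that its components are single points. So $M$ commutes with $S$ for all $(\eta,\tau)$.

Put $\lambda=(\rho'-\rho)/\rho$, respectively $\lambda=\rho_V/\rho$. Then
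$$M-\lambda S=\begin{pmatrix}X&Y\\Z&X^t\end{pmatrix}$$
is independent of $\tau$. It commutes with $\partial_\tau S$, so $Y=0$ and $X=X^t$. Thus it has at most three distinct eigenvalues.

Equality of its eigenvalues on $z_i$ and $z_j$ is an invariant equivalence relation. By Lemma 2, $M-\lambda S$ is scalar. By (2), it sends $(n,0)$ to $(\lambda\eta,0)$. Hence $\lambda=0$ and $M=0$. Finally, $A_0,A_1,A_2,\rho$, and hence $m$, are recovered smoothly from $S_m$. ∎

If $(\xi,\tau)$ is real, $\tau>0$, and $\rho\tau^2$ is a simple eigenvalue of $A(\xi)$, then nearby zeros of $f$ form a branch $\tau=H(\xi)$. Its *velocity* is $v=\nabla_\xi H$. A *reflection pair* for a unit vector $\nu$ consists of two such zeros with the same $\tau$ and with $v\cdot\nu>0>v'\cdot\nu$.

**Lemma 4.** *For all $n$, $\nu$ and $V\neq0$, there is a reflection pair with $\xi'-\xi\parallel n$ and $V\{\xi,\xi'\}\ne0$.*

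*Proof.* Take $\tau=1$ and small real $\eta$ outside the zero set of the discriminant. Each ordered eigenvalue of $A(\eta+sn)$ crosses $\rho$ on both sides of $s=0$. So all six roots are real, and they are bounded away from zero. The velocities are bounded and $v_j\cdot(\eta+s_jn)=1$, so $s_jv_j\cdot n>0$.

Partial fractions give
$$\frac{\partial_\nu f}{f}=\sum_j\frac{r_j}{s-s_j},\qquad r_j=\frac{v_j\cdot\nu}{v_j\cdot n}.$$
Expansion at $s=\infty$ shows that $\sum r_js_j=\ell(\eta)$ is linear.

Suppose the numbers $v_j\cdot\nu$ never take both signs at the same $\eta$. Then the same holds for $r_js_j$, so $r_j=O(|\ell(\eta)|)$. By continuity, $\partial_\nu f$ vanishes identically in $s$ when $\ell(\eta)=0$. This contradicts (G2).

Both signs therefore occur on an open set of $\eta$. Since $f$ is irreducible and $\partial_\nu f\not\equiv0$, we can arrange that no $v_j\cdot\nu$ vanishes there. If all the corresponding Born amplitudes vanished, (1) would make $\operatorname{span}\{z_j:v_j\cdot\nu>0\}$ invariant under $\partial_VS$. Lemma 3 would give $V=0$. ∎

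**Lemma 5.** *Let $m_1,m_2$ be sufficiently close to a good $m$, and let the real matrix $L$ be sufficiently close to $I$. Suppose*
$$\det(A_{m_2}(L\xi)/\rho_2-\tau^2)=\det(A_{m_1}(\xi)/\rho_1-\tau^2).$$
*Then $L$ is a multiple of an orthogonal matrix. If $L=I$, then $C_1/\rho_1=C_2/\rho_2$.*

*Proof.* Normalize the densities to one. Scalings and rotations can be absorbed into $C_2$. By polar decomposition it suffices to show that
$$(\mathcal A,L)\longmapsto\det(A(L\xi)-\tau^2),\qquad L=L^t,\quad\det L=1,$$
is an immersion at $(\mathcal A,I)$.

A vector $(\dot{\mathcal A},b)$ in the kernel of the differential gives $\dot A(\xi)=\dot{\mathcal A}(\xi^2)+2\mathcal A(\xi\odot b\xi)$ with $\operatorname{tr}(A^j\dot A)=0$ for $j=0,1,2$. Here $b$ is symmetric and traceless.

By (G1), outside finitely many $[\xi]\in\mathbb{CP}^2$, all eigenspaces of $A(\xi)$ are one-dimensional. There the commutant of $A$ has basis $I,A,A^2$. Thus $B\mapsto[B,A]$ is an isomorphism from the antisymmetric matrices onto the symmetric matrices trace-orthogonal to $I,A,A^2$. We obtain $\dot A=[B(\xi),A]$ with $B$ holomorphic outside a finite subset of $\mathbb{CP}^2$. By Hartogs' theorem $B$ is constant, and by uniqueness it is real.

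Put $X=b-B$. Symmetry of $\dot{\mathcal A}$ now gives
$$\mathcal A(q\odot Xq,\xi^2)=\mathcal A(q^2,\xi\odot X\xi).\tag{3}$$
For eigenvectors $q,\xi$ of $X$ with different eigenvalues, this implies $C(q\odot\xi,q\odot\xi)=0$. That is impossible if they are real or mutually conjugate, since $q\odot\xi$ is then real and nonzero. As $X$ is traceless, it is nilpotent.

If $X\neq0$, choose real $\xi$ with $q=X\xi\ne0$ and $Xq=0$. Apply (3) to $(q,\xi)$ and $(q,\xi+q)$ and subtract. This gives $\mathcal A(q^2,q^2)=0$, again impossible. So $X=0$, and therefore $b=B=0$ and $\dot{\mathcal A}=0$. ∎

## 3. A single scattering formula

Let $G_m(t)$ be the causal Green operator of $P_m$, with Dirichlet conditions if there is a boundary. It is symmetric on $L^2(dx)$.

Let $W$ be an open ball, let $p\in\partial W$, and let $\nu$ be the outer normal at $p$. Two media *match in $W$ at $p$* if, for some neighbourhood $U$ of $p$, they agree on $W\cap U$ and
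$$1_{W\cap U}\big(G_{m_1}(t)-G_{m_2}(t)\big)1_{W\cap U}=0\quad\text{for small }t.$$
By finite propagation speed, this depends only on the germs at $p$. We may therefore multiply $m_i-m_1(p)$ by a cutoff. The media are then defined on $\mathbb R^3$, constant outside a compact set, and globally as regular as their germs. We call this *localizing*. In this section the media match and are $C^k$.

We use the Zygmund spaces $C_*^\sigma$, which contain $C^\sigma$ for integer $\sigma$. Write $D=-i\nabla$. For $\delta>0$ fixed below, split $z=z^\flat+z^\sharp$ by a smooth low-pass filter, with $z^\flat$ having spectrum in $|\zeta|\le\delta\omega$. If $z\in C_*^\sigma$, then $\|z^\sharp\|_\infty=O(\omega^{-\sigma})$ as $\omega\to\infty$. Conversely, a bounded $z$ is $C_*^\sigma$ near $p$ if its Littlewood–Paley pieces are $O(\omega^{-\sigma})$ on a fixed neighbourhood of $p$.

### Waves and measurements

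Fix a reflection pair $(\xi_*,\xi_*')$ at $p$. Let $H(x,\xi)$ and $H'(x,\xi')$ be its branches, with real unit eigenvectors $q,q'$. Choose, in this order, a small $\delta\le|\xi_*-\xi_*'|/10$, a small time $r$, and a small ball $B_*$ centred at $p$. The parameters $\xi,\xi'$ range over the balls of radius $\delta/4$ about $\xi_*,\xi_*'$.

Take either medium and a real $a\in C_c^\infty(B_*)$. The standard WKB construction for a simple eigenvalue gives, for $|t|\le2r$,
$$w=\omega^{-1}e^{i\omega\phi}\sum_{j=0}^{11}\omega^{-j}a_j,\qquad Pw=O(\omega^{-10}),$$
where
$$\phi_t+H(x,\nabla\phi)=0,\qquad \phi(0,x)=x\cdot\xi,\qquad a_0(0,x)=a(x)q(x,\xi).$$
The amplitudes are supported on the rays through $\operatorname{supp}a$, and there $|\nabla\phi-\xi_*|<\delta/3$. With $a_0=\mathfrak a\,q(x,\nabla\phi)$, the leading transport equation is the conservation law
$$\partial_t(\rho\phi_t\mathfrak a^2)=\partial_j(C_{ijkl}q_iq_k\,\partial_l\phi\,\mathfrak a^2).\tag{4}$$
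Construct $w'$ in the same way from $H'$ and $\xi'$.

The wave $w$ is supported in $W$ for $-2r\le t\le-r$, and $w'$ is supported in $W$ for $r\le t\le2r$. There they are also WKB waves of the other medium. They can be *continued* in that medium to $|t|\le2r$, without caustics when $r$ is small.

Let $\vartheta(t)$ rise smoothly from zero to one inside $(-2r,-r)$. Put
$$F_0=[P,\vartheta]w,\qquad F=\kappa(x)\chi_0(D/\omega)F_0.$$
Here $\kappa\in C_c^\infty(W\cap U)$ equals one near the spatial support of $F_0$, and $\chi_0\in C_c^\infty(B(\xi_*,\delta))$ equals one on $B(\xi_*,\delta/2)$. Nonstationary phase gives $F-F_0=O(\omega^{-10})$ in $L^2$. Since $\kappa$ is smooth, the part of $F$ with frequencies outside $\omega B(\xi_*,\delta)$ is $O(\omega^{-\infty})$. Define $F'$ likewise, reversing time.

Let $u$ be the forward solution of $Pu=F$, and $u'$ the backward solution of $Pu'=F'$. From now on we include the time cutoffs in $w,w'$. Then $u-w$ and $u'-w'$ are $O(\omega^{-10})$ in energy norm. Because the media match, the number
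$$\mathcal R(\xi,\xi')=-\iint u\cdot\overline{F'}\,dx\,dt$$
is the same for both.

**Lemma 6.** *Let $m\in C_*^\sigma$, $\sigma\ge k$, be either medium, with its waves $w,w'$. Suppose $\|\tilde m\|_\infty=O(\omega^{-\sigma})$ and $m-\tilde m$ has spectrum in $|\zeta|\le2\delta\omega$. If $r$ is small enough, depending on $m,\sigma,\delta$, then*
$$\mathcal R=\iint\tilde m[w,w']\,dx\,dt+O(\omega^{-\sigma-10}),\tag{5}$$
*uniformly in $\xi,\xi'$. In particular, $\mathcal R=O(\omega^{-\sigma})$.*

*Proof.* We first show that $u$ stays localized in frequency. The vector $\mathbf u=(\partial_tu,\varepsilon(u))$ satisfies
$$\partial_t\mathbf u=\mathcal L\mathbf u+(\rho^{-1}F,0).$$
The first-order operator $\mathcal L$ is skew-adjoint for the energy inner product. Its coefficients, after subtracting constants, have Fourier transforms $O(\langle\theta\rangle^{1-\sigma})$.

Choose a smooth $\gamma$ with $0\le\gamma\le1$, equal to zero on $B(\xi_*,\delta)$ and to one outside $B(\xi_*,2\delta)$. Put $\Theta(\zeta)=\omega^{(\sigma-6)\gamma(\zeta/\omega)}$. The Fourier kernel of $\Theta(D)\mathcal L\Theta(D)^{-1}-\mathcal L$ vanishes unless $\zeta$ or $\zeta'$ is $O(\omega)$. With $\theta=\zeta-\zeta'$, it is therefore bounded by a constant times
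$$\langle\theta\rangle^{1-\sigma}(\omega+|\theta|)\,\big|\Theta(\zeta)/\Theta(\zeta')-1\big|.$$
The last factor is $O(|\theta|\log\omega/\omega)$ for $|\theta|\le\omega/\log\omega$, and it is always at most $\omega^{\sigma-6}$. Schur's test gives operator norm $O(\log\omega)$. The same test bounds $\Theta(D)\rho^{-1}\Theta(D)^{-1}$ uniformly.

Since $\Theta(D)F=O(1)$, the energy estimate gives $\|\Theta(D)\mathbf u\|_2=O(\omega^{c_1r})$, with $c_1$ independent of $r$. Take $c_1r\le1$. Let $\chi\in C_c^\infty(B(\xi_*,3\delta))$ equal one on $B(\xi_*,2\delta)$, and put $u_0=\chi(D/\omega)u$. Then $u-u_0=O(\omega^{7-\sigma})$ in energy norm. Define $u_0'$ in the same way.

Expanding and integrating by parts,
$$\iint m[u-u_0,u'-u_0']=-\mathcal R-\iint F\cdot\overline{u_0'}-\iint u_0\cdot\overline{F'}+\iint m[u_0,u_0'].$$
The left side is $O(\omega^{14-2\sigma})=O(\omega^{-\sigma-10})$. The two source integrals are $O(\omega^{-\infty})$ by separation of frequencies.

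The last integral only sees frequencies of $m$ of length at least $4\delta\omega$, so $m$ may be replaced there by $\tilde m$. Replacing $u_0,u_0'$ by $w,w'$ then costs $O(\omega^{-\sigma-10})$. For the last assertion of the lemma, take $\tilde m=m^\sharp$. ∎

### Focusing

We now use the phases normalized at $t=0$. For $x_0\in B_*$, put
$$Y_\zeta=\{(\xi,\xi'):\xi'-\xi=\zeta,\ H(x_0,\xi)=H'(x_0,\xi')\}.$$
Since $v\neq v'$, the four defining equations are independent. Thus $Y_\zeta$ is a surface with the smooth positive measure $d\mu=\delta_0(\zeta+\xi-\xi')\delta_0(H-H')\,d\xi\,d\xi'$, where $\delta_0$ is the Dirac measure.

**Lemma 7.** *Let $\Psi=\phi-\phi'-x_0\cdot(\xi-\xi')$. Let $b(t,x,\xi,\xi')$ be a compactly supported $C^{10}$ amplitude, with $|t|+|x-p|=O(r)$ on its support. For bounded $z$,*
$$\Big(\frac\omega{2\pi}\Big)^4\int e^{i\omega\Psi}b\,z(x)\,dt\,dx\,d\xi\,d\xi'=\beta(D/\omega)z(x_0)+O(\omega^{-1}\|z\|_\infty),$$
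*where $\beta(\zeta)=\int_{Y_\zeta}b(0,x_0,\cdot)\,d\mu$. The estimate is uniform in $x_0$ and for $b$ bounded in $C^{10}$.*

*Proof.* Put $X=(t,x-x_0)$. The part of $\Psi$ linear in $X$ is
$$\Psi_0=(x-x_0)\cdot(\xi-\xi')-t\big(H(x_0,\xi)-H'(x_0,\xi')\big).$$
The difference $\Psi-\Psi_0$ and its parameter derivatives are $O(|X|^2)$. Also
$$\nabla_{\xi,\xi'}\Psi_0=\big(x-x_0-tv,\,-(x-x_0-tv')\big)$$
has length comparable to $|X|$.

Interpolate linearly between $(\Psi,b)$ and $(\Psi_0,b(0,x_0,\cdot))$. Differentiate in the interpolation parameter, and integrate by parts eight times in $(\xi,\xi')$. For $|X|=O(r)$, this shows that the two $(\xi,\xi')$-integrals differ by
$$O\big((\omega|X|^2+|X|)\langle\omega X\rangle^{-8}\big)=O\big(\omega^{-1}\langle\omega X\rangle^{-6}\big).$$
For larger $|X|$, only the frozen integral is present, and it satisfies the same bound. Integration against $\omega^4z\,dX$ gives the stated error. The frozen term is evaluated by Fourier inversion. ∎

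For $\alpha(\xi,\xi')\in C_c^\infty$, *focusing* means applying
$$(\omega/2\pi)^4\int e^{-i\omega x_0\cdot(\xi-\xi')}\alpha\,(\cdots)\,d\xi\,d\xi'.$$
Let $\mathcal R_\alpha(x_0)$ be the focused measurement. If $a(x_0)=1$, Lemmas 6 and 7 give
$$\mathcal R_\alpha(x_0)=\beta_\alpha(D/\omega)m(x_0)+O(\omega^{-\sigma-1}),\qquad \beta_\alpha(\zeta)V=\int_{Y_\zeta}\alpha\,V\{\xi,\xi'\}\,d\mu.\tag{6}$$
Here $m$ is the medium in which the phases are normalized. We used that $\beta_\alpha(D/\omega)$ annihilates $m^\flat$.

## 4. Local uniqueness

Call $m\in C^K(\overline U;\mathcal V_+)$ *$K$-rough* if, for every rational $V\in\mathcal V$ and every rational $\zeta\ne0$, there are arbitrarily large $\omega$ and decompositions
$$m=m^\circ+\omega^{-K-1/2}V\cos(\omega\zeta\cdot x)+e,\qquad \|m^\circ\|_{C^{K+1}}<\omega^{1/4},\quad\|e\|_\infty<\omega^{-K-1}.\tag{7}$$

**Lemma 8.** *Let a localized $C^K$ medium $m$ be $K$-rough near $x_0$. Let $\beta\in C_c^4(\mathbb R^3;\mathcal V^*\otimes\mathbb C)$ be supported in an open half-space bounded by a plane through $0$. If $\beta(D/\omega)m(x_0)=O(\omega^{-K-1})$, then $\beta=0$.*

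*Proof.* Otherwise choose rational $\zeta,V$ with $\beta(\zeta)V\ne0$. Let $\psi\in C_c^\infty$ be supported in the half-space and equal to one on $\operatorname{supp}\beta$. Then $\psi(D/\omega)m=O(\omega^{-K})$ everywhere. Along the sequence in (7), near $x_0$,
$$\psi(D/\omega)m=\tfrac12\omega^{-K-1/2}Ve^{i\omega\zeta\cdot x}+O(\omega^{-K-3/4}).$$
The kernel of $\beta(D/\omega)$ has bounded $L^1$ norm, and its $L^1$ norm outside a fixed ball is $O(\omega^{-1})$. So $\omega^{K+1/2}|\beta(D/\omega)m(x_0)|\to\frac12|\beta(\zeta)V|$ along that sequence, a contradiction. ∎

**Proposition 9.** *Let $K\ge k+4$. Suppose that, near $p$, $m_1$ is $K$-rough and $m_2$ is $C^k$. If $m_1(p)$ is good and the media match in $W$ at $p$, then they agree near $p$.*

*Proof.* **Step 1: $m_2$ is $C_*^{K-4}$ near $p$.**

Suppose it is $C_*^\sigma$ near $p$, with $k\le\sigma\le K-5$, and localize. Normalize the waves in $m_2$. Lemma 6 for $m_1$ gives $\mathcal R_\alpha=O(\omega^{4-K})$. So (6) gives
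$$\beta_\alpha(D/\omega)m_2(x_0)=O(\omega^{-\sigma-1}),\tag{8}$$
uniformly for $x_0$ near $p$.

Fix $\zeta_0\ne0$. By Lemma 4 and homogeneity, there are 22 reflection pairs with $\xi'-\xi=\pm\zeta_0$ whose Born amplitudes form a basis of $\mathcal V^*$. For each, choose $\alpha\ge0$ positive at the pair and with small support. The resulting functionals $\beta_\alpha(\pm\zeta)$ form a basis for $(x_0,\zeta)$ near $(p,\zeta_0)$. The signs cause no difficulty: $m_2$ is real, so complex conjugation of (8) replaces $\beta_\alpha(\zeta)$ by $\beta_\alpha(-\zeta)$.

Multiplying $\alpha$ by a function of $(x_0,\xi'-\xi)$ multiplies $\beta_\alpha$ by that function. We can therefore invert this basis. We obtain $\psi(D/\omega)m_2=O(\omega^{-\sigma-1})$ near $p$ for every smooth $\psi$ supported near $\zeta_0$. A finite partition of an annulus shows that $m_2$ is $C_*^{\sigma+1}$ near $p$. Finitely many repetitions prove the claim. Localize again.

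**Step 2: $C_1/\rho_1=C_2/\rho_2$ near $p$.**

Choose $\xi_*$ near $\nu$ at which the eigenvalues are simple, and choose one branch. Since $v\cdot\xi_*=H>0$ and velocities are bounded, $v\cdot\nu>0$. Use the reflection pair $(\xi_*,-\xi_*)$, with
$$H'(x,\xi')=H(x,-\xi'),\qquad q'(x,\xi')=q(x,-\xi').$$
Normalize the waves in $m_1$. Let $H_i$ be the branch in $m_i$, and $\varphi_i^t$ its Hamiltonian flow. Let $y(t;x,\xi)$ be the base point of $\varphi_2^{t+r}\varphi_1^{-r}(x,\xi)$.

We claim that, for $x\in B_*$ and $\xi,\tilde\xi$ near $\xi_*$,
$$y(t;x,\xi)=y(-t;x,\tilde\xi)\quad\text{for some }|t|\le2r.\tag{9}$$
Rescaling $\tilde\xi$ does not change its ray, so assume $H_1(x,\xi)=H_1(x,\tilde\xi)$. If (9) fails, choose $a$ supported very near $x$, and $\alpha\geq0$ supported very near $(\xi,-\tilde\xi)$, both equal to one at these points. The continued waves in $m_2$ then have disjoint supports. Lemma 6 for $m_2$ gives $\mathcal R_\alpha=O(\omega^{-K-2})$. By (6) for $m_1$ and Lemma 8, $\beta_\alpha=0$. But for $V=(0,1)$ the Born amplitude is $-\tau^2q\cdot q'<0$. This proves (9).

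The velocities on any open part of the branch span $\mathbb R^3$. Otherwise some $\partial_ef$, $e\ne0$, would vanish on the irreducible surface $f=0$, hence identically, which is impossible. Before choosing $r$, fix three covectors near $\xi_*$ with independent velocities at $p$. Let $\xi_1,\xi_2,\xi_3$ range over small neighbourhoods of them, and put $y_i(t)=y(t;x,\xi_i)$.

By (9), $y_i(t_{ij})=y_j(t_{ji})$ with $t_{ji}=-t_{ij}$. Hence
$$\big(y_1(t_{12})-y_1(t_{13})\big)+\big(y_2(t_{23})-y_2(t_{21})\big)+\big(y_3(t_{31})-y_3(t_{32})\big)=0.$$
For small $r$, the three average velocities in this identity are independent. So $t_{12}=t_{13}$, $t_{23}=t_{21}$ and $t_{31}=t_{32}$. Antisymmetry forces all these times to be zero. Thus $\Phi(x)=y(0;x,\xi_1)$ is independent of $\xi_1$.

Both flows preserve the one-form $\xi\cdot dx$, and $H_1=H_2$ in $W$. Therefore
$$\varphi_2^r\varphi_1^{-r}(x,\xi)=(\Phi(x),L(x)\xi),\qquad H_2(\Phi(x),L(x)\xi)=H_1(x,\xi)$$
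on an open set of $\xi$, where $L=(d\Phi)^{-t}=I+O(r)$. By irreducibility, the polynomial identity of Lemma 5 holds for $m_1(x)$, $m_2(\Phi(x))$ and $L(x)$. So $\Phi$ is conformal.

Liouville's theorem states that a $C^4$ conformal map of a connected open subset of $\mathbb R^3$ is a Möbius transformation. Our map is the identity on $B_*\cap W$, because backward rays from that set stay in $W$. Hence $\Phi$ is the identity on $B_*$. The last assertion of Lemma 5 completes this step.

**Step 3: $\rho_1=\rho_2$ near $p$.**

Now $m_2=hm_1$ near $p$, where $h=e^{2g}$ and $g=0$ in $W$. Localize $m_1$ and $h$ so that this relation holds globally. For any reflection pair, let $w_1,w_1'$ be the waves in $m_1$, and $w_2,w_2'$ their continuations in $m_2$.

The phases coincide. By (4), $e^gw_2$ and $w_1$ have the same leading amplitude. Hence, for some vector amplitude $b$,
$$e^g\varepsilon(w_2)-\varepsilon(w_1)=\omega^{-1}e^{i\omega\phi}\big(ib\odot\nabla\phi-a_0\odot\nabla g\big)+O(\omega^{-2}),\tag{10}$$
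and similarly for the primed waves. For $V\in\mathcal V$, we can write
$$hV[w_2,w_2']-V[w_1,w_1']=\omega^{-1}e^{i\omega(\phi-\phi')}\big(E_V+O(\omega^{-1})\big),$$
where $E_V$ is linear in $V$ and the remainder is estimated in $C^{10}$.

Suppose $h\in C_*^\sigma$ with $K-4\le\sigma\le K+1$. Apply (5) to both media, using
$$\tilde m_1=m_1^\sharp,\qquad \tilde m_2=m_2-h^\flat m_1^\flat=hm_1^\sharp+h^\sharp m_1^\flat.$$
Subtract, and replace $m_1^\flat$ by $m_1$ at a cost $O(\omega^{-\sigma-K})$. This gives
$$\iint h^\sharp m_1[w_2,w_2']+\iint\big(hm_1^\sharp[w_2,w_2']-m_1^\sharp[w_1,w_1']\big)=O(\omega^{-K-6}).$$
Focusing and Lemma 7 yield
$$\beta_0(D/\omega)h(x_0)+\omega^{-1}\beta_1(D/\omega)m_1(x_0)=O(\omega^{-\sigma-1}+\omega^{-K-2}).\tag{11}$$
Here, with $Q=m_1(x_0)\{\xi,\xi'\}$ and with $E_V$ evaluated at $(0,x_0)$,
$$\beta_0(\zeta)=h(x_0)^{-1}\int_{Y_\zeta}\alpha Q\,d\mu,\qquad \beta_1(\zeta)V=\int_{Y_\zeta}\alpha E_V\,d\mu.$$
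The second term of (11) is $O(\omega^{-K-1})$. Lemma 4 with $V=m_1(p)$ supplies, in each direction, a pair with $Q\ne0$. The argument of Step 1 now shows that $h$ is $C_*^{K+1}$ near $p$. Localize once more and take $\sigma=K+1$.

Use the pair $(\xi_*,-\xi_*)$ from Step 2, and fix $x_0$ near $p$. At this pair $Q=-2\rho_1\tau^2$, so we may assume $Q\ne0$ throughout. If $\beta_0=0$, then (11) and Lemma 8 give $\beta_1=0$.

It follows that $E_V/Q$ is constant on each $Y_\zeta$. Indeed, take for $\alpha$ the difference of narrow bumps at two points of $Y_\zeta$, each normalized by a function of $\xi'-\xi$ so that their contributions to $\beta_0$ cancel. Then shrink the bumps.

Let $(\xi,\xi')=(\eta+sn,\eta+s'n)\in Y_\zeta$, with $n\parallel\zeta$ and $\eta\ne0$. Put $e=\eta/|\eta|$ and $e'=n\times e$. Choose $\rho_V=0$ and
$$C_V(E,E')=E(e,e)E'(e',e')+E(e',e')E'(e,e).$$
At the point $(-\zeta/2,\zeta/2)\in Y_\zeta$, both leading strains vanish on $n^\perp\times n^\perp$. So $E_V=0$ there, and therefore also at $(\xi,\xi')$.

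Now compute $E_V$ at $(\xi,\xi')$ from (10). The terms containing $b$ or $b'$ vanish, because $\xi\cdot e'=\xi'\cdot e'=0$. What remains is
$$0=E_V=\pm i|\eta|\,\big(e'\cdot\nabla g(x_0)\big)\det(q,q',n).$$
If $\nabla g(x_0)\ne0$, choose $n$ near $\xi_*/|\xi_*|$ and not parallel to $\nabla g(x_0)$. Then $\det(q,q',n)$ vanishes on an open set of real $(\eta,\tau)$, contrary to Lemma 2. Hence $g$ is constant near $p$, and the constant is zero. ∎

## 5. Boundaries and interfaces

**Proof of Theorem B.** The proof only requires a $C^j$ boundary. It is a blow-up argument in the spirit of [B].

By finite propagation speed, we can reduce $T$ and replace $\Omega$ by its intersection with a small ball about $p$. Use Dirichlet data $\vartheta(t)\varphi(x)$, where $0\le\vartheta\in C_c^\infty(0,T/2)$ and $\int\vartheta=1$. Take Laplace transforms with parameter $\lambda>0$, and divide by $\hat\vartheta(\lambda)\ge e^{-\lambda T/2}$.

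The tractions agree for $t<T$ and remain bounded in $H^{-1/2}$ afterwards. Hence the DN forms of
$$-\operatorname{div}(C\varepsilon(u))+\lambda^2\rho u=0$$
for the two media differ by $O(e^{-\lambda T/2})\|\varphi\|_{H^1}\|\varphi'\|_{H^1}$. By Green's identity, this difference equals
$$\int(C'-C)\big(\varepsilon(u),\overline{\varepsilon(u')}\big)+\lambda^2(\rho'-\rho)\,u\cdot\overline{u'}.\tag{12}$$
Here $u$ solves the equation for $m$ with data $\varphi$, and $u'$ solves it for $m'$ with data $\varphi'$.

Flatten the boundary by a chart whose differential at $p$ is the identity. Let $n$ be the inner normal. Rescale by $y=\lambda(x-p)$, and take data that are fixed, smooth and compactly supported in $y$.

By Korn's inequality, the rescaled forms are uniformly coercive on $H_0^1$. Testing with $e^{2\epsilon|y|}(u-\varphi)$, for small $\epsilon$, bounds $e^{\epsilon|y|}u$ uniformly in $H^1$. The coefficients converge locally uniformly. So the solutions converge to those of the constant-coefficient half-space problem, first weakly and then, by coercivity, strongly in $H^1$.

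Thus $m(p)$ and $m'(p)$ have the same half-space DN form. Take the tangential Fourier transform. The Cauchy data of decaying solutions form the three-dimensional spectral subspace of $S(\eta,\tau=i)$ belonging to $\operatorname{Im}s>0$. This subspace is common to both Stroh matrices. Lemma 3 gives $m(p)=m'(p)$. The same argument applies at all nearby boundary points.

Suppose the derivatives of order less than $\ell$ agree on the boundary near $p$, where $1\le\ell\le j$. In flattened coordinates, $m'-m=x_3^\ell V(x)$ with $V$ continuous. The leading term of (12) gives
$$\int_{y_3>0}y_3^\ell\Big(C_{V(p)}\big(\varepsilon(u),\overline{\varepsilon(u')}\big)+\rho_{V(p)}\,u\cdot\overline{u'}\Big)dy=0$$
for all the limiting solutions. The exponential bound justifies passing to the limit.

By Plancherel, this identity holds separately for each tangential frequency $\eta$. For simple roots $s_a,s_b$ in the upper half-plane, $\int_0^\infty y^\ell e^{i(s_a-\bar s_b)y}dy\ne0$. Hence $V(p)\{\eta+s_an,\eta+\bar s_bn\}=0$. By (1), $\partial_{V(p)}S$ preserves the decaying subspace. Lemma 3 gives $V(p)=0$, and likewise at nearby boundary points. Induction completes the proof. ∎

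**Proposition 10.** *Let a $C^k$ surface $\Sigma$ divide a small ball about $p\in\Sigma$ into $B^-$ and $B^+$. Suppose $m_1=m_2$ on $B^-$, and $1_{B^-}(G_{m_1}(t)-G_{m_2}(t))1_{B^-}=0$ for small $t$. Suppose $m_2|_{B^+}$ is $C^k$ up to $\Sigma$, and $m_1|_{B^+}$ extends across $\Sigma$ to a $K$-rough medium that is good at $p$, with $K\geq k+4$. Then $m_1=m_2$ near $p$.*

*Proof.* We first show that, near $p$ and for short times, equality of the Green operators on $B^-$ is equivalent to equality of the DN maps of $B^+$ on $\Sigma$.

Suppose the DN maps agree. Take the $m_1$-wave generated by a smooth source in $B^-$. Replace it on $B^+$ by the $m_2$-wave with the same trace. The result satisfies the transmission conditions, so it is the $m_2$-wave generated by that source.

Conversely, let $u_1$ be the $m_1$-wave in $B^+$ with smooth data supported near $p$. Extend it to $B^-$ by a smooth extension of those data. The source $F=P_{m_1}u_1$ is smooth in time with values in $H^{-1}$, and is supported in $\overline{B^-}$. By translation and mollification it is a limit of smooth sources in $B^-$. So the causal solution of $P_{m_2}u_2=F$ agrees with $u_1$ on $B^-$. The two waves have the same trace, the same traction from $B^-$, and the same jump in traction. Their tractions from $B^+$ therefore agree.

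The DN condition does not involve the medium in $B^-$. We may thus replace that common medium by the rough extension of $m_1|_{B^+}$. By Theorem B, the modified $m_2$ is $C^k$ across $\Sigma$. Apply Proposition 9 with a ball $W\subset B^-$ tangent to $\Sigma$ at $p$. ∎

## 6. Global uniqueness

Let $U$ be a bounded smooth domain. Call $m\in C^K(\overline U;\mathcal V_+)$ *admissible* if it has the following properties.

**(a)** It is $K$-rough.

**(b)** It is good at every point of every segment in $U$ with rational endpoints.

**(c)** Let $z,R,R',c,\theta$ be rational, with $B(z,R)\subset U$, $0<R'<R$ and $0<c<c(m)$. Every $H^1$ solution of $P_mu=0$ on $(-\theta,\theta)\times B(z,R)$ that vanishes for $|x-z|<R'$ also vanishes for $|t|<\theta-R/c$.

**Lemma 11.** *Admissible media form a residual subset of $C^K(\overline U;\mathcal V_+)$.*

*Proof.* (a) Fix $V,\zeta,j$. The existence of (7) with some $\omega>j$ is an open condition. It is dense: start from a smooth medium and add the cosine term, whose $C^K$ norm is $O(\omega^{-1/2})$.

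(b) For one segment $I$, the condition is open. By Lemma 1, $\mathcal E-m(I)$ has measure zero in $\mathcal V$. So an arbitrarily small constant perturbation of $m$ satisfies it.

(c) Holmgren's theorem says that a solution of an analytic system which vanishes on one side of a noncharacteristic $C^1$ hypersurface vanishes near that hypersurface [J]. Nonzero conormals with $|\tau|\le c|\xi|$ are noncharacteristic here. Sweeping with the surfaces
$$|x-z|=\lambda\big(R-c\sqrt{(t-t_0)^2+\epsilon^2}\big),\qquad0<\lambda\le1,$$
proves (c) for analytic media.

Now fix the rational data, an integer $j$, and a member $\psi$ of a countable dense set of test functions supported in $|t|<\theta-R/c$. Consider the media with $c(m)\ge c+1/j$ that have a solution $u$ vanishing for $|x-z|<R'$, with $\|u\|_{H^1}\le j$ and $\iint u\cdot\psi=1$. This set is closed by weak compactness. It contains no polynomial medium, so it is nowhere dense. These countably many sets cover all failures of (c). ∎

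**Proposition 12.** *Let $K\geq k+4$. Suppose the pieces of $m\in\mathcal M^K(N)$ extend to admissible media $m_i$ on domains $U_i\supset\overline\Omega_i$, and let $0<c<\min_ic(m_i)$. If $m'\in\mathcal M^k(N')$, with $N'$ of class $C^k$, and $\Lambda_m^{\Gamma,T}=\Lambda_{m'}^{\Gamma,T}$, then $m=m'$ almost everywhere on $\{2d_\Gamma<cT\}$.*

*Proof.* Attach to $\Omega$ a small ball $B_0$ centred on $\Gamma$, with $\overline B_0\cap\partial\Omega\subset\Gamma$. Extend both media to $W_0=B_0\setminus\overline\Omega$ by the adjacent $m_i$. Let $G,G'$ be their Green operators on $\Omega^*=\Omega\cup B_0$. The gluing argument in Proposition 10 gives $1_{W_0}(G-G')(t)1_{W_0}=0$ for $t<T$.

Put $\Sigma=(\partial\Omega\cap B_0)\cup N\cup N'$. Outside the relative boundary of $N\cap N'$ in $N$, this set is locally a single $C^k$ surface. Call such points *regular*. The other points form a closed nowhere dense subset of $N$.

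A *route* is a polygonal path in $\Omega^*$ with these properties:

- It starts in $W_0$, ends outside $\Sigma$, and has length less than $cT/2$.
- It meets $\Sigma$ finitely often, transversally and at regular points.
- All values of $m$ along it, including one-sided values, are good.

The second property holds for an open dense set of vertices, by Sard's theorem and the nowhere density just noted. We can therefore take rational vertices, and (b) supplies the third property. As $B_0$ varies, the endpoints of routes are dense in $\{2d_\Gamma<cT\}$.

Let $O\subset\Omega^*$ be the largest open set on which $m=m'$ almost everywhere. It suffices to show that every route lies in $O$.

*Transfer of data.* Suppose a solution of $P_mu=0$ near a route of length $\ell$ vanishes near the initial point for $t<t_0$. Applying (c) along a chain of small balls shows that it vanishes near the endpoint for $t<t_0-\ell/c$. At a crossing of $N$, the solution already vanishes on the near side, so it solves the equation of the next extended medium $m_i$ across $N$. The strict inequality $c<\min c(m_i)$ absorbs the small losses in this chain.

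Now let $W\subset O$ be open, and suppose each of its points ends a route in $O$ of length at most $\ell<cT/2$. For $\varphi\in C_c^\infty(O)$, the function $(G-G')(t)\varphi$ solves the homogeneous equation in $O$. Taking $\varphi$ supported in $W_0$, we get $1_W(G-G')(t)1_{W_0}=0$ for $t<T-\ell/c$. Symmetry of the Green operators and a second continuation give
$$1_W(G-G')(t)1_W=0\qquad(t<T-2\ell/c).\tag{13}$$

*Induction on the number of crossings.* A route without crossings lies in $W_0\subset O$. Let $p$ be the last crossing of a route $\gamma$, parametrized by arclength on $[0,\ell]$. The points on the near side of a small ball about $p$ end routes with fewer crossings. Those routes lie in $O$ by induction. Equation (13) and Proposition 10 give $p\in O$.

Choose $s_0$ just after this crossing with $\gamma([0,s_0])\subset O$. Choose $\epsilon>0$ with $B(\gamma(s_0),\epsilon)\subset O$ and $\ell+\epsilon<cT/2$. We also require that the closed $\epsilon$-neighbourhood of $\gamma([s_0,\ell])$ lies in $\Omega^*\setminus\Sigma$, and that $m$ is good there.

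Consider the set of $s\in[s_0,\ell]$ such that $B(\gamma(s'),\epsilon)\subset O$ for all $s'\in[s_0,s]$. It is nonempty and closed. For $s$ in this set, (13) holds for $W=B(\gamma(s),\epsilon)$ and small $t$. Proposition 9 applies at each point of $\partial W$, so $\overline W\subset O$. The set is therefore also open in $[s_0,\ell]$, and the whole route lies in $O$. ∎

**Proof of Theorem A.** We first write the competing media as an increasing union of precompact classes. Every $C^{k+1}$ interface is the image of one of countably many smooth interfaces under a $C^{k+1}$ diffeomorphism $\Upsilon$ of $\overline\Omega$. Let $\mathcal K_j$ consist of the media $m''\circ\Upsilon^{-1}$ such that:

- the interface of $m''$ is among the first $j$ of these;
- $\Upsilon$, $\Upsilon^{-1}$ and the pieces of $m''$ have $C^{k+1}$ norm at most $j$;
- the stiffness and density of $m''$ are at least $1/j$.

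By Arzelà–Ascoli, every sequence in $\mathcal K_j$ has a subsequence converging boundedly almost everywhere to a piecewise $C^k$ medium with a $C^k$ interface.

DN maps converge weakly under bounded almost-everywhere convergence of uniformly positive media. Indeed, for fixed smooth data the solutions are bounded in $H^1((0,T)\times\Omega)$. Every weak limit solves the limiting problem. Hence the traction pairings $\iint m[u,\varphi]$, with $\varphi$ a smooth test function, converge.

Fix $\Gamma$ from a countable base of $\partial\Omega$, a rational $T$, a rational ball $B\Subset\Omega$, and an integer $j$. Let $Z$ be the set of $m\in\mathcal M^l(N)$ such that
$$2\sup_Bd_\Gamma+1/j\le c(m)T$$
and such that some $m'\in\mathcal K_j$ satisfies
$$\Lambda_m^{\Gamma,T}=\Lambda_{m'}^{\Gamma,T},\qquad\|m-m'\|_{L^1(B)}\ge1/j.\tag{14}$$
Every medium for which the conclusion of Theorem A fails belongs to one of these countably many sets. We show that each is nowhere dense.

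Otherwise the closure of $Z$ contains all piecewise smooth media in some $C^K$ ball about a piecewise smooth medium $m^0$, and we may take $K\ge k+4$. Every piecewise $C^K$ medium in this ball is then a uniform limit of elements of $Z$. By the compactness and continuity above, it satisfies (14) with some piecewise $C^k$ medium $m'$.

Extend the pieces of $m^0$ smoothly to domains $U_i\supset\overline\Omega_i$. Take these domains so small that all speeds exceed some $c$ with $2\sup_Bd_\Gamma<cT$. By Lemma 11, the extensions can be approximated in $C^K$ by admissible media with the same speed bound. Their restrictions form a medium in the ball. For this medium, Proposition 12 contradicts (14).

Thus each $Z$ is nowhere dense. The complement $\mathcal G$ of the union of their closures is a dense $G_\delta$ set with the required property. ∎

## References

[B] R. M. Brown, *Recovering the conductivity at the boundary from the Dirichlet to Neumann map: a pointwise result*, J. Inverse Ill-Posed Probl. 9 (2001).

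[BHKU] S. Bhattacharyya, M. V. de Hoop, V. Katsnelson, G. Uhlmann, *Recovery of piecewise smooth density and Lamé parameters from high-frequency exterior Cauchy data*, arXiv:2203.08735.

[CNO] C. I. Cârstea, G. Nakamura, L. Oksanen, *Uniqueness for the inverse boundary value problem of piecewise homogeneous anisotropic elasticity in the time domain*, arXiv:1903.01178.

[DDDZ] H. Diao, Y. Dong, U. Durdiev, W. Zhou, *Fixed-frequency and finite-time uniqueness in three-dimensional isotropic elasticity*, arXiv:2611.07642.

[H] S. Hansen, *Propagation of polarization in transmission problems*, arXiv preprint (2021).

[HILV] M. V. de Hoop, J. Ilmavirta, M. Lassas, A. Várilly-Alvarado, *Reconstruction of generic anisotropic stiffness tensors from partial data around one polarization*, arXiv preprint (2023).

[HNZ] M. V. de Hoop, G. Nakamura, J. Zhai, *Unique recovery of piecewise analytic density and stiffness tensor from the elastic-wave Dirichlet-to-Neumann map*, arXiv:1803.01091.

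[HUV] M. V. de Hoop, G. Uhlmann, A. Vasy, *Recovery of material parameters in transversely isotropic media*, arXiv:1902.09394.

[ISSW] J. Ilmavirta, M. Salo, H. Schlüter, D. Windisch, *Boundary determination from the anisotropic elastic Dirichlet-to-Neumann map*, arXiv:2611.04856.

[J] F. John, *On linear partial differential equations with analytic coefficients. Unique continuation of data*, Comm. Pure Appl. Math. 2 (1949).

[KLU] Y. Kurylev, M. Lassas, G. Uhlmann, *Rigidity of broken geodesic flow and inverse problems*, Amer. J. Math. 132 (2010).

[Ra] L. Rachele, *An inverse problem in elastodynamics: uniqueness of the wave speeds in the interior*, J. Differential Equations 162 (2000).

[SH] C. C. Stolk, M. V. de Hoop, *Microlocal analysis of seismic inverse scattering in anisotropic elastic media*, Comm. Pure Appl. Math. 55 (2002).

[SUV] P. Stefanov, G. Uhlmann, A. Vasy, *The transmission problem in linear isotropic elasticity*, arXiv:1904.03842.

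[Z] J. Zhai, *Determination of the density in the linear elastic wave equation*, arXiv:2503.12825.
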